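\documentclass[a4paper,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\Cat}{\mathrm{Cat}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cre}{cr}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{An Immersion Theorem for Topological Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

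\begin{abstract}
Let $\alpha(n)$ be the number of ones in the binary expansion of $n$. Cohen proved that closed smooth $n$-manifolds immerse in $\R^{2n-\alpha(n)}$. We study the same problem without a smooth structure. For all $n$ outside a set of density zero, we prove that every closed topological or piecewise linear $n$-manifold has a locally flat immersion in Euclidean space of dimension
\[ 2n-\tfrac23\,\alpha(n)+O(\log\log n). \]
The coefficient $2/3$ cannot be replaced by a number larger than $1$. The result follows from a desuspension theorem for the Spivak fibration of an arbitrary finite Poincar\'e complex, whose proof is independent of Cohen's theorem.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

For an integer $n\ge0$, let $\alpha(n)$ denote the number of ones in its binary expansion. It satisfies
\begin{equation}\label{eq:alpha}
\alpha(2n)=\alpha(n),\qquad \alpha(m+n)\le\alpha(m)+\alpha(n).
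\end{equation}
Homology and cohomology have coefficients in $\F$, and $\mathcal A$ is the mod $2$ Steenrod algebra. Closed manifolds and Poincar\'e complexes are connected, and the latter are finite. An immersion of a topological or piecewise linear (PL) manifold is a map which is locally a flat embedding in the same category. A spherical fibration has \emph{rank} $c$ if its fibre is $S^{c-1}$.

Whitney \cite{wh} immersed every smooth $n$-manifold, $n\ge2$, in $\R^{2n-1}$. Massey \cite{ma} showed that the normal Stiefel--Whitney classes of a closed $n$-manifold satisfy
\[ \bar w_i=0\quad\text{for } i>n-\alpha(n). \]
Brown and Peterson determined all relations among these classes \cite{bp64} and constructed a universal space for normal bundles \cite{bp79}. Using their work, Cohen \cite{co} proved the immersion conjecture: every closed smooth $n$-manifold immerses in $\R^{2n-\alpha(n)}$.

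Massey's relations are consequences of Poincar\'e duality, so they suggest the same bound for PL and topological manifolds. Immersion theory is available in both categories, by Haefliger and Poenaru \cite{hp} and by Lees \cite{le}. Cohen's proof, however, uses the space $BO$ and generators of the smooth cobordism ring. It does not apply to a manifold whose Spivak fibration has no vector bundle reduction. We know of no earlier bound for all closed PL or topological $n$-manifolds which improves on $2n$ by more than a fixed constant.

In this paper we obtain an improvement which, for almost all $n$, has the largest possible order of magnitude. For $n\ge1$, let $\beta(n)$ be the largest integer $r$ with $0\le r<n$ such that
\begin{equation}\label{eq:beta}
\alpha(N)>r\quad\text{for all integers $N$ with } |N-n|\le r.
\end{equation}
Our main result concerns Poincar\'e complexes.

\begin{theorem}\label{thm:main}
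Suppose that $\beta(n)\ge5$. The Spivak fibration of any $n$-dimensional Poincar\'e complex is represented by a spherical fibration of rank
\[ n-\big\lfloor\tfrac23\beta(n)\big\rfloor+3. \]
\end{theorem}

For manifolds it has the following consequence.

\begin{theorem}\label{thm:imm}
Suppose that $\beta(n)\ge5$. Every closed topological or PL $n$-manifold immerses in Euclidean space of dimension
\[ 2n-\big\lfloor\tfrac23\beta(n)\big\rfloor+3. \]
\end{theorem}

\begin{remark}
Theorem \ref{thm:imm} falls short of the bound $2n-\alpha(n)$ in two ways. The coefficient is $2/3$ rather than $1$, and $\beta(n)$ is much smaller than $\alpha(n)$ for some $n$, such as $n=2^j-1$. We do not decide whether the exact bound holds for PL or topological manifolds.
\end{remark}

\begin{remark}
The proof shows that the obstruction to desuspending the Spivak fibration has high Adams filtration. The coefficient $2/3$ comes from the slope $1/2$ of the Adams vanishing line.
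\end{remark}

Let $\iota(n)$ be the least $m$ such that every closed topological $n$-manifold immerses in $\R^m$. The next statement holds equally for PL manifolds.

\begin{corollary}\label{cor:dens}
For $n$ in a set of natural density one,
\[ 2n-\alpha(n)\ \le\ \iota(n)\ \le\ 2n-\tfrac23\,\alpha(n)+O(\log\log n), \]
and
\[ \big(\tfrac13-o(1)\big)\log_2n\ \le\ 2n-\iota(n)\ \le\ \big(\tfrac12+o(1)\big)\log_2n. \]
\end{corollary}

\begin{proof}
The product of the spaces $\R P^{2^j}$, over the powers $2^j$ in the binary expansion of $n$, has $\bar w_{n-\alpha(n)}\neq0$. An immersion of codimension $c$ has a normal spherical fibration of rank $c$. This gives the classical lower bound for $\iota(n)$.

Let $\lambda(n)$ be the length of the longest run of ones in the binary expansion of $n$. Put $v=\lceil\log_2\alpha(n)\rceil$ and $h=\lfloor n/2^v\rfloor$, and take $n$ large. If $|N-n|\le\alpha(n)$, then $\lfloor N/2^v\rfloor$ is $h-1$, $h$ or $h+1$. We have
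\[ \alpha(h)\ge\alpha(n)-v,\qquad \alpha(h\pm1)\ge\alpha(h)-\lambda(n). \]
Hence $\alpha(N)\ge\alpha(n)-v-\lambda(n)$, and so
\[ \beta(n)\ge\alpha(n)-\lambda(n)-\lceil\log_2\alpha(n)\rceil-1. \]
Among the integers $n<2^J$, the proportion with $\lambda(n)\ge2\log_2J$ is at most $1/J$. By the law of large numbers, $\alpha(n)=(\frac12+o(1))\log_2n$ on a set of density one. Now apply Theorem \ref{thm:imm}.
\end{proof}

Section \ref{s:imm} deduces Theorem \ref{thm:imm} from Theorem \ref{thm:main}. In Section \ref{s:exis} we reduce Theorem \ref{thm:main} to the vanishing of a stable homotopy class $\Theta_k(X)$. Section \ref{s:desc} describes a natural filtration of the group containing this class. In Section \ref{s:main} we show that $\Theta_k(X)$ lies so deep in the filtration that it must be zero.

\section{Proof of Theorem \ref{thm:imm}}\label{s:imm}

Let $\Cat$ be $\mathrm{Top}$ or $\mathrm{PL}$, and let $BG_c$ and $BG$ classify spherical fibrations of rank $c$ and stable spherical fibrations. We recall three results.

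\begin{enumerate}
\item For $c\ge3$ and $n\ge5$, the germs of codimension $c$ locally flat neighbourhoods $N$ of a closed $\Cat$ $n$-manifold $M$ are classified by maps $M\to B\widetilde{\Cat}_c$. The image of $N$ in $[M,B\Cat]$ is $\tau_N|_M-\tau_M$. The space $B\widetilde{\Cat}_c$ is the homotopy pullback of $B\Cat\to BG\leftarrow BG_c$. See Rourke and Sanderson \cite{rs68,rs70}.
\item If $m\ge5$, a stably trivial $\Cat$ microbundle of rank $m$ over a complex of dimension less than $m$ is trivial \cite{hw,ks}.
\item If $M$ is a closed locally flat submanifold of positive codimension in an $m$-manifold $N$, and $\tau_N$ is trivial near $M$, then a neighbourhood of $M$ immerses in $\R^m$ \cite{hp,le,la}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:imm}]
Put $c=n-\lfloor\frac23\beta(n)\rfloor+3$. Since $5\le\beta(n)<\alpha(n)$, we have $n\ge63$ and $c\ge3$. The manifold $M$ has the homotopy type of a finite Poincar\'e complex \cite{ks}, and its stable normal microbundle reduces its Spivak fibration. By Theorem \ref{thm:main}, the Spivak fibration lifts to $BG_c$.

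By (1), $M$ has a neighbourhood $N$ of dimension $n+c$ with $\tau_N|_M$ stably trivial. By (2), $\tau_N|_M$ is trivial, and hence $\tau_N$ is trivial near $M$. By (3), a neighbourhood of $M$ immerses in $\R^{n+c}$. We restrict this immersion to $M$.
\end{proof}

\section{Existence of the Obstruction}\label{s:exis}

We work in the $\infty$-categories of spaces and spectra, within a fixed universe. A \emph{natural map} is a morphism in an $\infty$-category of functors, and it is \emph{null} if it is null in that category. A spectrum is $a$-connective if its homotopy groups vanish below degree $a$. We write $\tau_{\le a}$ and $\tau_{\ge a}$ for Postnikov truncations and covers.

A parametrized spectrum $\E$ over a space $B$ is a functor from $B$ to spectra, and $B^{\E}$ denotes its colimit. Constructions on spectra are applied to $\E$ fibrewise. If all fibres of $\E$ are equivalent to the sphere spectrum $\Sph$, then $\E$ is a stable spherical fibration and $B^\E$ is its Thom spectrum.

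For a spectrum $E$, the Tate diagonal and the boundary map of the norm sequence give a natural map
\[ \delta_E\colon E\to(E\wedge E)^{tC_2}\to\Sigma(E\wedge E)_{hC_2}. \]
This is Klein's obstruction to desuspending $E$ \cite{kl05}. Let $\sigma$ be the sign representation of $C_2$. For $k\ge1$ put
\[ \Psi_kE=\Sigma\,(S^{k\sigma}\wedge E\wedge E)_{hC_2},\qquad
\phi=\Sigma^{-k}\delta_{\Sigma^kE}\colon E\to\Psi_kE. \]

Let $X$ be an $n$-dimensional Poincar\'e complex. Regard its Spivak fibration $\nu$ as a parametrized spectrum with fibre $\Sph$, and let $[X]\in\pi_n(X^\nu)$ be a fundamental class. Define
\[ \Theta_k(X)=\phi_*[X]\in\pi_n(X^{\Psi_k\nu}). \]

\begin{theorem}\label{thm:theta}
Suppose that $3\le n\le2k-2$. If $\Theta_k(X)=0$, then $\nu$ is represented by a spherical fibration of rank $k+1$.
\end{theorem}

This is a form of metastable obstruction theory, and we derive it from two known results. The first is Poincar\'e duality with parametrized coefficients; see \cite{kl07}.

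\begin{lemma}\label{lem:pd}
For any parametrized spectrum $\mathcal F$ over $X$, evaluation on $[X]$ is a bijection from the homotopy classes of maps $\nu\to\mathcal F$ over $X$ to $\pi_n(X^{\mathcal F})$. \qed
\end{lemma}

Let $\mathcal T$ be the $\infty$-category of finite spectra $E$ equipped with a lift of the Tate diagonal to $(E\wedge E)^{hC_2}$, that is, with a nullhomotopy of $\delta_E$. The diagonal of a finite pointed space $Y$ makes $\Sigma^\infty Y$ an object of $\mathcal T$. The second result is the quadratic case of Heuts's description \cite{he} of the Goodwillie tower of pointed spaces.

\begin{lemma}\label{lem:heuts}
For finite pointed spaces $Y$ and $Y'$, the map $\Map_*(Y,Y')\to\Map_{\mathcal T}(\Sigma^\infty Y,\Sigma^\infty Y')$ is equivalent to $\Map_*(Y,Y')\to\Map_*(Y,P_2Y')$, where $P_2$ is the second Goodwillie approximation to the identity. \qed
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:theta}]
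By Lemma \ref{lem:pd}, the map $\phi\colon\nu\to\Psi_k\nu$ is null over $X$. A nullhomotopy lifts $\Sigma^k\nu$ to a functor $X\to\mathcal T$.

The spectrum $(\Sigma^k\Sph\wedge\Sigma^k\Sph)_{hC_2}$ is $2k$-connective, so the space of nullhomotopies of $\delta_{\Sigma^k\Sph}$ is connected. Thus every value of our functor is equivalent to $\Sigma^\infty S^k$, and we have a map $X\to B\Aut_{\mathcal T}(\Sigma^\infty S^k)$.

The map $S^k\to P_2S^k$ is $(3k-2)$-connected, by the metastable EHP sequence. Lemma \ref{lem:heuts} therefore shows that
\[ B\Aut_*(S^k)\to B\Aut_{\mathcal T}(\Sigma^\infty S^k) \]
is at least $(2k-2)$-connected. Since $X$ is homotopy equivalent to a complex of dimension $n$ \cite{wa}, our map lifts to $B\Aut_*(S^k)$. The lift classifies a fibration with fibre $S^k$ which represents $\nu$.
\end{proof}

\section{Describing the Obstruction Group}\label{s:desc}

Fix $k\ge1$. Let $H$ be the mod $2$ Eilenberg--MacLane spectrum. We write $\otimes$ for the tensor product of $H$-modules, and reserve $\wedge$ for the smash product over $\Sph$.

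Let $\C$ be the $\infty$-category of pairs $(B,\E)$, where $B$ is a pointed connected space and $\E$ is a parametrized spectrum over $B$ with $0$-connective fibres. A morphism consists of a pointed map $f\colon B\to B'$ and a map $\E\to f^*\E'$. It is essential that the fibres need not be spheres.

Let $\D$ be the $\infty$-category of pairs $(V,M)$ of $H$-modules, with $V$ $1$-connective and $M$ $0$-connective. Define $L\colon\C\to\D$ and $R\colon\D\to\C$ by
\[ L(B,\E)=(H\wedge\Sigma^\infty B,\ H\wedge B^\E),\qquad R(V,M)=(\Omega^\infty V,\ \underline M), \]
where $\underline M$ is constant. A morphism $(B,\E)\to R(V,M)$ is a pointed map $B\to\Omega^\infty V$ together with a map of spectra $B^\E\to M$. Hence $L$ is left adjoint to $R$.

Let $C_2$ act on $B\times B$ by interchanging the factors. By an \emph{equivariant spectrum over} $B\times B$ we mean a parametrized spectrum over $(B\times B)_{hC_2}$. The external smash square $\LL$ of $\E$, with fibre $\E_x\wedge\E_y$ at $(x,y)$, is an example. For such an object $\X$ put
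\[ U\X=H\wedge(B\times B)^{\X},\qquad T\X=\Sigma\,(S^{k\sigma}\wedge B^{\Delta^*\X})_{hC_2}, \]
where $\Delta$ is the diagonal of $B$. Both functors are exact, and $T\LL=B^{\Psi_k\E}$.

The functor $U$ takes values in $H$-modules with $C_2$-action. Its right adjoint sends $K$ to the constant object $\underline K$. Using the unit of this adjunction, define
\[ I\X=\fib(\X\to\underline{U\X}),\qquad G^s=T(I^s\LL),\qquad G_s=T(\underline{UI^s\LL}). \]
These constructions are functorial in $(B,\E)$. We obtain fibre sequences
\begin{equation}\label{eq:tower}
G^{s+1}\to G^s\to G_s\qquad(s\ge0)
\end{equation}
of functors from $\C$ to spectra, with $G^0(B,\E)=B^{\Psi_k\E}$.

We first show that the layers $G_s$ factor through $\D$. Write $V_+=H\oplus V$, and let $\mathcal A_*=\pi_*(H\wedge H)$.

\begin{proposition}\label{prop:layers}
There are functors $K_s$ from $\D$ to $H$-modules with $C_2$-action such that $G_s\simeq\Gamma_s\circ L$, where
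\[ \Gamma_s(V,M)=\Sigma\,\big(S^{k\sigma}\wedge(V_+\otimes K_s(V,M))\big)_{hC_2}. \]
Moreover, there is a natural injection of graded vector spaces
\begin{equation}\label{eq:inj}
\pi_*K_s(V,M)\subset\Sigma^{-s}\,(\pi_*V_+)^{\otimes2s}\otimes\mathcal A_*^{\otimes s}\otimes(\pi_*M)^{\otimes2}.
\end{equation}
\end{proposition}

\begin{proof}
For an $H$-module $K$ with $C_2$-action, consider
\[ \epsilon\colon(V_+\otimes V_+)\wedge K\to H\wedge K\to K, \]
given by the projection $V_+\to H$ and the action of $H$. The source is an $H$-module through its left factor. The group $C_2$ interchanges the two copies of $V_+$ and acts on $K$. Set
\[ K_0=M\otimes M,\qquad K_{s+1}=\Sigma^{-1}\fib\big(\epsilon\colon(V_+\otimes V_+)\wedge K_s\to K_s\big). \]
The map $\epsilon$ is onto on homotopy groups, and the homotopy of its source is $(\pi_*V_+)^{\otimes2}\otimes\mathcal A_*\otimes\pi_*K_s$. This proves \eqref{eq:inj} by induction.

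Now let $(V,M)=L(B,\E)$, so that $V_+=H\wedge B_+$. Then $U\LL=K_0$. Also $U\underline K=(V_+\otimes V_+)\wedge K$, and $\epsilon$ is the counit of the adjunction. For any $\X$ the composite
\[ U\X\to U(\underline{U\X})\xrightarrow{\ \epsilon\ }U\X \]
is the identity. So the fibre $UI\X$ of the first map is naturally equivalent to $\Sigma^{-1}\fib(\epsilon)$. By induction, $UI^s\LL\simeq K_s(V,M)$, naturally in $(B,\E)$. Finally, $B^{\Delta^*\underline K}=B_+\wedge K=V_+\otimes K$, which gives the formula for $G_s$.
\end{proof}

For a spherical fibration, the tower \eqref{eq:tower} can be compared with an Adams tower. We need a weak form of the Adams vanishing theorem \cite{ad}.

\begin{lemma}\label{lem:adams}
Let $P$ be an $\mathcal A$-module which vanishes below degree $a$ and is free over the exterior algebra on $Sq^1$. Then $\mathrm{Ext}_{\mathcal A}^{s,t}(P,\F)=0$ for $t-s<a+2s-3$. \qed
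\end{lemma}

\begin{proposition}\label{prop:vanish}
Let $B$ be a finite connected complex, and let $\E$ have fibre $\Sph$. Suppose that $k$ is odd and $d<2\ell-3$. Then
\[ \pi_{k+1+d}\,G^\ell(B,\E)\to\pi_{k+1+d}\,G^0(B,\E) \]
is the zero homomorphism.
\end{proposition}

\begin{proof}
The space of $H$-modules equivalent to $H$ is contractible. Hence there is an equivariant Thom isomorphism $H\wedge\LL\simeq\underline H$.

Let $\bar H=\fib(\Sph\to H)$. We construct maps $I^s\LL\to\bar H^{\wedge s}\wedge\LL$ over $\LL$, starting from the identity. Given the $s$-th map, the composite
\[ I^s\LL\to\bar H^{\wedge s}\wedge\LL\to H\wedge\bar H^{\wedge s}\wedge\LL\simeq\underline{H\wedge\bar H^{\wedge s}} \]
factors through the unit $I^s\LL\to\underline{UI^s\LL}$, by adjunction. Passing to fibres gives the next map. Applying $T$, we find that $G^\ell\to G^0$ factors through $\bar H^{\wedge\ell}\wedge G^0\to G^0$. Its image in homotopy therefore has Adams filtration at least $\ell$.

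The cells of $B$ give a finite filtration of $G^0$ whose quotients are finite wedges of spectra $\Sigma^{i+1}\R P_k^\infty$ with $i\ge0$. Thus $G^0$ is $(k+1)$-connective. Since $k$ is odd, its homotopy groups are finite $2$-groups, and its Adams spectral sequence converges to them.

Furthermore, $G^0$ is the Thom spectrum of a spherical fibration over $B\times\R P^\infty$. Stably, this fibration restricts to $\E\wedge\E$ on $B$ and to $k$ times the Hopf line bundle on $\R P^\infty$. Its first Stiefel--Whitney class is therefore the generator of $H^1(\R P^\infty)$. As a module over the exterior algebra on $Sq^1$, we obtain
\[ H^*(G^0)\cong H^*(B)\otimes\widetilde H^*(\Sigma\R P_k^\infty), \]
and this module is free. By Lemma \ref{lem:adams}, the $E_2$-term vanishes in stem $k+1+d$ in all filtrations $s\ge\ell$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s:main}

\subsection{Outline of the Proof}

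In view of Theorem \ref{thm:theta} and Proposition \ref{prop:vanish}, what remains is to lift $\Theta_k(X)$ up the tower \eqref{eq:tower}. We prove a lifting statement for all objects of $\C$ at once.

\begin{theorem}\label{thm:lift}
Let $d\ge0$, $\ell\ge1$ and $k=n-d-1\ge1$. Suppose that $d+\ell\le\beta(n)$. For every $(B,\E)$ in $\C$, the image of
\[ \phi_*\colon\pi_n(B^\E)\to\pi_nG^0(B,\E) \]
is contained in the image of $\pi_nG^\ell(B,\E)$.
\end{theorem}

The obstruction to each step of the lifting is a natural map into a layer $G_s$. By Proposition \ref{prop:layers}, such a map can be studied on the objects $R(V,M)$, whose underlying spaces are products of Eilenberg--MacLane spaces. The use of these spaces as universal examples goes back to Brown and Peterson \cite{bp64}.

The homology of $\Omega^\infty V$ in degree $N$ is built from tensor products whose factors depend only on connective covers of $V$, with connectivities adding up to at least $\alpha(N)$. Such tensor products have no natural maps to the low homotopy of $\Gamma_s$. Subsection \ref{ss:pre} gives the vanishing criterion, Subsections \ref{ss:em} and \ref{ss:nat} verify its hypotheses, and Subsection \ref{ss:end} finishes the proof.

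\subsection{Preliminaries}\label{ss:pre}

Let $\ii=(i_1,\dots,i_j)$ be a nonempty sequence of positive integers, and put $|\ii|=i_1+\dots+i_j$. For $x=(V,M)$ in $\D$ and $S\subset[j]=\{1,\dots,j\}$, let
\[ x_S=\Big(V\oplus\bigoplus_{t\in S}\tau_{\ge i_t}V,\ M\Big). \]
These objects form a cube under the projections.

For a functor $F$ from $\D$ to spectra, define the cross effect $\cre_\ii F(x)$ to be the total fibre of the cube $S\mapsto F(x_S)$. The projections have compatible sections, so $\cre_\ii F(x)$ is a summand of $F(x_{[j]})$, and
\begin{equation}\label{eq:cr}
\pi_a\cre_\ii F(x)=\bigcap_{t=1}^j\ker\big(\pi_aF(x_{[j]})\to\pi_aF(x_{[j]\setminus\{t\}})\big).
\end{equation}
In particular, $\cre_\ii$ commutes with Postnikov truncations. It also commutes with exact functors, such as homotopy orbits. The sum map $x_{[j]}\to x$ induces a natural map $\nabla\colon\cre_\ii F\to F$, which is natural in $F$ as well.

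We regard a functor to $\F$-vector spaces as a functor to spectra concentrated in degree zero. We say that such a functor $P$ has \emph{level} $i$ if it depends only on $V$, satisfies $P(0)=0$, and carries $\tau_{\ge i}V\to V$ to an isomorphism.

The next lemma is a weighted version of Pirashvili's vanishing lemma \cite{pi}. The use of that lemma together with binary expansions is familiar from the work of Franjou, Lannes and Schwartz \cite{fls}.

\begin{lemma}\label{lem:pir}
Let $P=P_0\otimes P_1\otimes\dots\otimes P_j$, where $P_0$ is any functor from $\D$ to $\F$-vector spaces and $P_t$ has level $i_t$ for $1\le t\le j$. If $\cre_\ii F\simeq0$, then every natural map $\Sigma^aP\to F$ is null.
\end{lemma}

\begin{proof}
The inclusions of the summands of $x_{[j]}$ give a natural homomorphism
\[ P(x)\cong P_0(x)\otimes\bigotimes_{t=1}^jP_t(\tau_{\ge i_t}V)\longrightarrow P(x_{[j]}). \]
Its composite with the $t$-th projection is zero, because on the $t$-th tensor factor it passes through $P_t(0)$. By \eqref{eq:cr}, it defines a natural map $e\colon P\to\cre_\ii P$, and $\nabla\circ e$ is the identity. For $g\colon\Sigma^aP\to F$ we therefore have
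\[ g\simeq g\circ\nabla\circ e\simeq\nabla\circ\cre_\ii(g)\circ e. \]
The last composite factors through $\cre_\ii F\simeq0$.
\end{proof}

\subsection{Mod $2$ Homology Groups of $\Omega^\infty V$}\label{ss:em}

\begin{lemma}\label{lem:em}
For $N\ge1$, the functor $V\mapsto H_N(\Omega^\infty V)$ has a finite natural filtration in which each quotient is a natural retract of a product $P_1\otimes\dots\otimes P_j$, where $P_t$ has level $i_t\ge1$ and
\[ i_1+\dots+i_j\ge\alpha(N). \]
\end{lemma}

\begin{proof}
By Serre's calculation \cite{se}, $H^*(K(\F,i))$ is a polynomial algebra on primitive generators. Its primitives form the $\mathcal A$-submodule generated by the fundamental class. This submodule embeds in $\F[y_1,\dots,y_i]$, where $|y_t|=1$, as the submodule generated by $y_1\cdots y_i$. Every monomial occurring there has exponents which are powers of $2$. Dually, $H_*(K(\F,i))$ is an exterior algebra on classes in degrees $q$ with $\alpha(q)\le i$.

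Let $Q_q(V)$ be the space of indecomposables of degree $q$ in the Pontryagin ring $H_*(\Omega^\infty V)$. The module $V$ is a direct sum of modules $\Sigma^iH$ with $i\ge1$. So $H_*(\Omega^\infty V)$ is an exterior algebra, and the summands with $i<\alpha(q)$ contribute nothing to $Q_q(V)$. It follows that $Q_q$ has level $\alpha(q)$. Neither conclusion depends on the choice of a splitting of $V$.

Filter $H_*(\Omega^\infty V)$ by the powers of its augmentation ideal. This filtration is natural and is finite in each degree. In degree $N$, its associated graded is the finite sum of the functors
\[ \bigotimes_q\Lambda^{s_q}Q_q,\qquad\sum_qs_q\,q=N. \]
If $s=2^{b_1}+\dots+2^{b_m}$ is a binary expansion, then the composite of comultiplication and multiplication
\[ \Lambda^s\to\Lambda^{2^{b_1}}\otimes\dots\otimes\Lambda^{2^{b_m}}\to\Lambda^s \]
is multiplication by an odd multinomial coefficient. Hence each summand is a natural retract of a product of functors $P_t=\Lambda^{2^{b_t}}Q_{q_t}$ with $\sum_t2^{b_t}q_t=N$. The functor $P_t$ has level $\alpha(q_t)$, and \eqref{eq:alpha} gives $\sum_t\alpha(q_t)\ge\alpha(N)$.
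\end{proof}

\subsection{Natural Maps to the Layers}\label{ss:nat}

\begin{lemma}\label{lem:conn}
The values of $\cre_\ii\Gamma_s$ are $(k+1+|\ii|-s)$-connective.
\end{lemma}

\begin{proof}
By \eqref{eq:inj}, the functor $\pi_*(V_+\otimes K_s)$ is a subfunctor of
\[ \Sigma^{-s}\,(\pi_*V_+)^{\otimes(2s+1)}\otimes\mathcal A_*^{\otimes s}\otimes(\pi_*M)^{\otimes2}. \]
Evaluate this at $x_{[j]}$ and expand the tensor power. The intersection of kernels in \eqref{eq:cr} is the sum of those terms in which each of the $j$ summands $\pi_*\tau_{\ge i_t}V$ occurs at least once. These terms lie in degrees at least $|\ii|-s$. Thus $\cre_\ii(V_+\otimes K_s)$ is $(|\ii|-s)$-connective. The exact functor $\Sigma(S^{k\sigma}\wedge-)_{hC_2}$ raises connectivity by $k+1$.
\end{proof}

From now on let $n,d,k,\ell$ be as in Theorem \ref{thm:lift}, and put $r=d+\ell$. Since $r\le\beta(n)$, we have $r<n$, and \eqref{eq:beta} holds for this $r$. Define a functor $A$ on $\C$ by
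\[ A(B,\E)=\tau_{\ge n}\big(B^{\tau_{\le r}\E}\big). \]

\begin{lemma}\label{lem:null}
For $0\le s<\ell$, every natural map $A\to\tau_{\le n+\ell-s}\,G_s$ is null.
\end{lemma}

\begin{proof}
Put $b=n+\ell-s$ and $F=\tau_{\le b}\Gamma_s$, so that the target is $F\circ L$. Since $L$ is left adjoint to $R$, precomposition with $R$ is left adjoint to precomposition with $L$. Hence there is a bijection between homotopy classes of natural maps
\[ [A,\ F\circ L]\cong[A\circ R,\ F]\cong[\tau_{\le b}(A\circ R),\ F]. \]

We have $b=k+1+r-s$. By Lemma \ref{lem:conn},
\begin{equation}\label{eq:crzero}
\cre_\ii F\simeq0\quad\text{whenever }|\ii|>r.
\end{equation}

The homotopy of $\tau_{\le b}(A\circ R)$ is concentrated in degrees $n\le a\le b$. In these degrees it is the homotopy of $(\Omega^\infty V)_+\wedge\tau_{\le r}M$. Since $M$ is an $H$-module, this is naturally isomorphic to
\[ \bigoplus_{q=0}^rH_{a-q}(\Omega^\infty V)\otimes\pi_qM. \]
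Each $N=a-q$ satisfies $|N-n|\le r$, so $N\ge1$ and $\alpha(N)>r$.

Refine the Postnikov filtration by Lemma \ref{lem:em}. This gives a finite natural filtration of $\tau_{\le b}(A\circ R)$ whose quotients are retracts of functors
\[ \Sigma^a\,(\pi_qM\otimes P_1\otimes\dots\otimes P_j), \]
where $P_t$ has level $i_t$ and $|\ii|>r$. By \eqref{eq:crzero} and Lemma \ref{lem:pir}, the group $[-,F]$ vanishes on each quotient. It takes cofibre sequences to exact sequences, so it vanishes on $\tau_{\le b}(A\circ R)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:end}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
For a $0$-connective spectrum $E$, the fibre of $E\wedge E\to\tau_{\le r}E\wedge\tau_{\le r}E$ is $(r+1)$-connective. Since $k+1+r=n+\ell$, the map
\[ G^0(B,\E)\to G^0(B,\tau_{\le r}\E) \]
becomes an equivalence after applying $\tau_{\le n+\ell}$. Thus $\phi$, applied to $\tau_{\le r}\E$, defines a natural map
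\[ \theta_0\colon A\to\tau_{\le n+\ell}\,G^0. \]
By the naturality of $\phi$, the homomorphism $\phi_*$ in the theorem is the composite
\[ \pi_n(B^\E)\to\pi_nA(B,\E)\xrightarrow{\ \theta_0\ }\pi_nG^0(B,\E). \]

We construct natural maps $\theta_s\colon A\to\tau_{\le n+\ell-s}\,G^s$ for $0\le s\le\ell$, each of which lifts the corresponding truncation of $\theta_0$. Suppose that $\theta_s$ is given, with $s<\ell$, and put $b=n+\ell-s$. By Lemma \ref{lem:null}, $\theta_s$ lifts to
\[ \Phi=\fib(\tau_{\le b}G^s\to\tau_{\le b}G_s). \]
The five lemma and \eqref{eq:tower} show that $G^{s+1}\to\Phi$ is an isomorphism on homotopy groups in degrees at most $b-1$. Define $\theta_{s+1}$ to be the composite
\[ A\to\Phi\to\tau_{\le b-1}\Phi\simeq\tau_{\le b-1}G^{s+1}. \]
The last map $\theta_\ell$ has target $\tau_{\le n}G^\ell$. Taking $\pi_n$, we conclude that $\phi_*$ factors through $\pi_nG^\ell(B,\E)$.
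\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $g=\lfloor\frac23\beta(n)\rfloor$, so that $g\ge3$. Choose $d\in\{g-3,g-2\}$ with $d\equiv n\pmod 2$, and put
\[ k=n-d-1,\qquad\ell=\lfloor d/2\rfloor+3. \]
Then $k$ is odd, $d<2\ell-3$, and
\[ d+\ell\le\tfrac32(g-2)+3\le\beta(n). \]
Also $n\ge63$ and $d<\alpha(n)\le\log_2(n+1)$, so $n\le2k-2$.

Let $X$ be an $n$-dimensional Poincar\'e complex, and choose a base point. By Theorem \ref{thm:lift}, the class $\Theta_k(X)$ lies in the image of $\pi_nG^\ell(X,\nu)$. By Proposition \ref{prop:vanish}, this image is zero. Theorem \ref{thm:theta} now represents $\nu$ by a spherical fibration of rank
\[ k+1=n-d\le n-g+3. \]
If the inequality is strict, we take one fibrewise suspension.
\end{proof}

\end{document}
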